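\documentclass[12pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[A dimension-free H\"older exponent]{The $p$-Laplace system and a dimension-free H\"older exponent for the gradient}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{35J47, 35J92, 35B65, 35B53}

\begin{abstract}
We study weak solutions $u:\Omega\subset\R^n\to\R^N$ of the system
$$\dv(|Du|^{p-2}Du)=0,\qquad 1<p<\infty .$$
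We prove that $Du$ is locally H\"older continuous with an exponent that depends on $p$ alone, and not on $n$ or $N$. The proof uses Gaussian averages in place of balls. Its two main ingredients are a monotonicity formula for high powers of $|Du|$ and an excess decay estimate whose smallness threshold is independent of the dimension.
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the interior regularity of \emph{$p$-harmonic maps}, that is, weak solutions $u\in W^{1,p}_{\mathrm{loc}}(\Omega,\R^N)$ of
\begin{equation}\label{pL}
\dv\big(|Du|^{p-2}Du\big)=0\quad\text{in }\Omega\subset\R^n,
\end{equation}
where $1<p<\infty$, $n\ge2$ and $N\ge1$. We ask whether the H\"older exponent of $Du$ can deteriorate when the dimensions grow and $p$ stays fixed.

For $p\ge2$, the H\"older continuity of $Du$ was proved by Ural'tseva \cite{Ura68} for equations and by Uhlenbeck \cite{Uhl77} for systems. Systems with $p<2$ were treated by Acerbi and Fusco \cite{AF89} and by Hamburger \cite{Ham92}; see \cite{DSV09} for a unified account. The proofs for systems rest on an alternative: on a given ball, either the supremum of $|Du|$ drops by a fixed factor on a smaller ball, or $Du$ is close to a nonzero constant and the system can be linearized. Both cases use Sobolev inequalities and ratios of volumes, so that the resulting exponent $\alpha_0(n,N,p)$ depends on the dimension. This exponent then limits the perturbative theory, such as partial regularity for degenerate problems \cite{DM04} and pointwise gradient estimates \cite{BCDKS18}.

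Much more is known for a single equation. Iwaniec and Manfredi \cite{IM89} found the optimal exponent in the plane. In a fixed higher dimension, Lee and Lee \cite{LL26} and Oh \cite{Oh26} treated $p>2$ close to $2$, and Ma, Wang and Zhu \cite{MWZ26} treated large $p$. The result closest to ours is due to Lee and Oh \cite[Theorem 1.2]{LO26}. For $N=1$ and every $p>2$, they obtain an exponent larger than $\frac1{p-1}$ that depends only on $p$. Their proof, which is computer assisted, uses Gaussian variables for $p$ near $2$ and a two-point maximum principle otherwise. It relies on the scalar equation in nondivergence form. For systems, Behn, Diening and Nowak \cite{BDN26} obtained explicit exponents when $n=2$ and $\frac76\le p\le7$, and they conjecture thresholds that do not involve $n$ or $N$. To our knowledge, no positive lower bound for the exponent that is uniform in $n$ and $N$ was known for any $p\ne2$.

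We prove such a bound for every $p\in(1,\infty)$. A blow-up argument reduces it to a Liouville theorem, and we prove the latter by running the classical alternative with the heat semigroup $P_t$ in place of averages over balls. The main difficulties, and the way they are overcome, are as follows.

\begin{itemize}
\item Integration by parts against a Gaussian produces the radial derivative $Du\,x/t$, and the trivial bound for it loses a factor $\sqrt n$. We add Uhlenbeck's Bochner identity to the conservation law for the stress-energy tensor, in a ratio for which this term enters a sum of squares (Lemma~\ref{lem:mono}).

\item In the degenerate regime, we apply this formula to a dyadic family of exponents and use the level set argument of De Giorgi \cite{DG57}. Slow growth of $|Du|$ then forces $Du$ to be close to a constant matrix $L$ (Lemma~\ref{lem:flat}).

\item In high dimension, Gaussians of variances $t$ and $2t$ are almost mutually singular. Hence the excess at one scale is not trivially bounded by the excess at a larger one. We obtain this bound from an identity in the spirit of Struwe's monotonicity formula \cite{Str88}, with a weight that is widened only in the directions seen by $L$ (Lemma~\ref{lem:prop}).

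\item That identity contains a term, supported where $|Du|$ is small, which the degenerate energy does not control. We remove it with a corrector built from a dimension-free mean value inequality (Lemma~\ref{lem:mean}). The system can then be linearized (Lemma~\ref{lem:decay}). This step replaces the $\mathcal A$-harmonic approximation of \cite{DS02}, whose constants depend on the dimension.
\end{itemize}

\subsection{Main results}

\begin{thm}\label{main}
For every $p\in(1,\infty)$ there exists $\alpha=\alpha(p)\in(0,1)$ with the following property. Let $n\ge2$ and $N\ge1$ be arbitrary, and let $u\in W^{1,p}_{\mathrm{loc}}(\Omega,\R^N)$ be a weak solution of \eqref{pL}. Then $Du\in C^{0,\alpha}_{\mathrm{loc}}(\Omega,\R^{N\times n})$, and for every ball $B_{4R}(x_0)\Subset\Omega$,
\begin{equation}\label{mainest}
R^{\alpha}[Du]_{C^{0,\alpha}(B_R(x_0))}\le C\bigg(\fint_{B_{4R}(x_0)}|Du|^p\,dx\bigg)^{1/p},
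\end{equation}
where $C=C(n,N,p)$.
\end{thm}

Combining \eqref{mainest} with the Caccioppoli inequality and letting $R\to\infty$, we get the following consequence.

\begin{cor}
Let $u:\R^n\to\R^N$ be $p$-harmonic. If $|u(x)|\le C(1+|x|)^{1+\alpha'}$ for some $C>0$ and $\alpha'<\alpha(p)$, then $u$ is affine.
\end{cor}

\begin{rem}
The dependence on $p$ cannot be removed. In polar coordinates, the planar map $r^\lambda(\cos2\vartheta,\sin2\vartheta)$ is $p$-harmonic if $\lambda>1$ solves $\lambda\big((p-1)(\lambda-1)+1\big)=4$. This gives $\alpha(p)<\frac3{p-1}$. The exponent produced by our proof is very small. We make no claim about its optimal value, and in particular none about the thresholds conjectured in \cite{BDN26}. The constant $C$ in \eqref{mainest} is not claimed to be dimension-free.
\end{rem}

\section{Preliminaries}

\subsection{Basic notation}
All vectors, matrices and tensors carry the Euclidean norm $|\cdot|$, and $P:Q$ is the inner product of matrices. The divergence of a matrix field is taken row by row. We set
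$$\kappa:=p-2,\qquad V(P):=|P|^{\kappa/2}P\quad\text{for }P\in\R^{N\times n}.$$
The letter $c\ge1$ denotes a constant that \emph{depends only on $p$}, and $f\sim g$ means $c^{-1}g\le f\le cg$. Any further dependence is displayed.

\subsection{Gaussian inequalities}
Let $\gamma_\Sigma$ be the centered Gaussian density with covariance matrix $\Sigma$. We use the same symbol for the corresponding measure. Put $\gamma_t:=\gamma_{tI}$ and $P_tf:=\gamma_t*f$, so that $P_0f=f$ and $\partial_tP_t=\frac12\Delta P_t$. When $\Sigma$ is clear from the context, we write
$$\gamma:=\gamma_\Sigma,\qquad \E f:=\int_{\R^n}f\gamma\,dx,\qquad y:=\Sigma^{-1}x .$$
Then $\nabla\gamma=-y\gamma$, $D^2\gamma=(y\otimes y-\Sigma^{-1})\gamma$, and $\E[X\cdot y]=\E[\dv X]$ for vector fields $X$.

The next lemma collects standard facts; see \cite{Bog98} for background. No constant in it depends on the dimension of the domain or of the target.

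\begin{lem}\label{lem:gauss}
Let $f$ take values in a Euclidean space, and let $t>0$.
\begin{itemize}
\item[(a)] If $\Sigma=tI$ and $1\le r<\infty$, then $\E|f-\E f|^r\le c(r)\,t^{r/2}\,\E|Df|^r$.
\item[(b)] If $\Sigma=tI$ and $\eta\in(0,1)$, then
$$\E|f|^2\le\eta t\,\E|Df|^2+c(\eta)(\E|f|)^2 .$$
In particular, if $\lambda>0$, $\Lambda\ge1$, $\E|f|^2\ge\lambda^2$ and $t\,\E|Df|^2\le \Lambda\lambda^2$, then $\gamma(\{|f|\ge\lambda/2\})\ge1/c(\Lambda)$.
\item[(c)] If $\Sigma\ge tI$ and $0\le j\le3$, then $|D^j(\gamma*f)|\le c\,t^{-j/2}\big(\gamma*|f|^{3/2}\big)^{2/3}$.
\item[(d)] If $\Sigma\ge tI$ and $F$ is a matrix field with $n$ columns, then
$$\E|Fy|^2\le2\,\E\big[|\dv F|^2+|DF|^2+t^{-1}|F|^2\big].$$
\item[(e)] $P_t|f|(z)\le e^{|z|^2/(2t)}\big(P_t|f|^2(0)\big)^{1/2}$ for every $z\in\R^n$.
\end{itemize}
\end{lem}

\begin{proof}
Part (a) is the Maurey--Pisier inequality \cite[Theorem 2.2]{Pis86}, combined with the equivalence of the moments of a Gaussian vector.

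For (b) we may assume $t=1$ and $f\ge0$. Let $T_s$ be the Ornstein--Uhlenbeck semigroup. The Hermite expansion gives $\|f-T_sf\|_2^2\le s\|\nabla f\|_2^2$. Hypercontractivity \cite{Nel73} gives $\|T_sf\|_2\le\|f\|_r$ with $r=1+e^{-2s}<2$. We interpolate $\|f\|_r$ between $\|f\|_1$ and $\|f\|_2$ and use Young's inequality. For the second assertion, apply the first to $(|f|-\lambda/2)_+$ with $\eta=1/(8\Lambda)$, and use H\"older's inequality.

For (c), the pairing of $D^j(\gamma*f)(x)$ with a unit tensor equals $\E[f(x+\cdot)\cdot H]$, where $H$ is a vector-valued Hermite polynomial of degree $j$ with $\E|H|^2\le j!\,t^{-j}$. By hypercontractivity, its $L^3(\gamma)$ norm is at most $ct^{-j/2}$.

Part (d) follows by applying the identity
$$\E(X\cdot y-\dv X)^2=\E\big[\Sigma^{-1}X\cdot X+\partial_iX_j\,\partial_jX_i\big]$$
to each row $X$ of $F$. Part (e) is the Cauchy--Schwarz inequality.
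\end{proof}

\subsection{Regularity results and identities for $p$-harmonic maps}
We use the classical theory in the following form; see \cite{Uhl77,AF89,DSV09}.

\begin{lem}\label{lem:classical}
There are $\alpha_0\in(0,1)$ and $C>0$, depending on $n,N,p$, such that every $p$-harmonic map $u$ in $B_{2R}$ satisfies
$$\sup_{B_R}|Du|^p+R^{p\alpha_0}[Du]_{C^{0,\alpha_0}(B_R)}^p+R^2\fint_{B_R}|D[V(Du)]|^2\,dx\le C\fint_{B_{2R}}|Du|^p\,dx .$$
Moreover, $u$ is smooth in the open set $\{Du\ne0\}$.
\end{lem}

We call a $p$-harmonic map $u:\R^n\to\R^N$ \emph{admissible} if $|Du|$ grows at most linearly. For such a map we set $\omega:=|Du|$ and, on $\{\omega>0\}$,
\begin{gather*}
Z:=\frac{Du}{\omega},\qquad g:=Z^TZ,\qquad A:=I+\kappa g,\\
\sigma:=\omega^{p-2},\qquad S:=\sigma Du,\qquad \D:=\sigma|D^2u|^2 .
\end{gather*}
On $\{\omega=0\}$ we set $S$, $\D$, and all products of $\sigma$ with derivatives of $u$ equal to zero. Note that $|Z|=\operatorname{tr}g=1$, $|\nabla\omega|\le|D^2u|$, and $\D\sim|D[V(Du)]|^2$ almost everywhere. By Lemma~\ref{lem:classical}, $\int_{B_R}\D\,dx$ grows polynomially in $R$. This justifies all integrations by parts at infinity below.

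For $|L|=1$ we define the \emph{excess density}
$$e_L:=|V(Du)-L|^2 .$$
It is well known (see, e.g., \cite{DE08}) that
\begin{equation}\label{equiv}
e_L\sim(1+\omega)^{p-2}|Du-L|^2\sim|S-L||Du-L|\sim\frac{\omega^p}p-L:Du+\frac{p-1}p .
\end{equation}
The constants are dimension-free, since only the plane spanned by $Du$ and $L$ is involved. In particular,
\begin{equation}\label{equiv2}
1\le ce_L\ \text{ where }|Du-L|\ge\tfrac14,\qquad |\sigma-1|^2\le c\sigma e_L\ \text{ where }\omega\ge\tfrac14 .
\end{equation}

On $\{\omega>0\}$ the system reads
\begin{equation}\label{nondiv}
\Delta u=-\kappa Z\nabla\omega .
\end{equation}
Hence $|\Delta u|\le c|D^2u|$. Since
$$\dv(\omega\nabla\omega)=|D^2u|^2+\dv(Du^T\Delta u)-|\Delta u|^2,$$
we get $\dv(\omega A\nabla\omega)=|D^2u|^2-\kappa^2|Z\nabla\omega|^2$. The product rule and \eqref{nondiv} then give, for every $q\in\R$,
\begin{equation}\label{pointwise}
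\begin{aligned}
\dv(\omega^{q-1}A\nabla\omega)&=\omega^{q-2}H_q,\\
\dv(\omega^qg)&=\omega^{q-1}\big((q-p)g\nabla\omega+\nabla\omega\big),
\end{aligned}
\end{equation}
where
$$H_q:=|D^2u|^2+(q-2)|\nabla\omega|^2+\kappa(q-p)|Z\nabla\omega|^2 .$$
If $\phi_0$ is a fixed smooth function whose derivative has compact support in $(0,\infty)$, then $\phi:=\phi_0(\omega)$ is smooth on $\R^n$, and \eqref{pointwise} yields
\begin{equation}\label{cutoff}
|\nabla\phi|^2+|\dv(A\nabla\phi)|\le c\D .
\end{equation}

Let $q\ge p$, and let $W$ be a Gaussian or a Gaussian multiplied by $|u-u_0|^2$ with $u_0\in\R^N$. Testing \eqref{pointwise} with $W$ and with $\nabla W$, respectively, we obtain
\begin{align}
\frac1q\int\omega^q\Delta W&=\int\omega^{q-2}H_qW+\kappa\int\omega^{q-1}Z\nabla\omega\cdot Z\nabla W,\label{Bo}\\
\frac1q\int\omega^q\Delta W&=\int\omega^qg:D^2W+(q-p)\int\omega^{q-1}Z\nabla\omega\cdot Z\nabla W.\label{EM}
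\end{align}
To justify this across the critical set, insert a factor $\zeta(\omega/\delta)$, where $\zeta$ is smooth, vanishes near $0$ and equals $1$ on $[1,\infty)$. The errors are bounded by a multiple of the integral of $\omega^{q-2}|\nabla\omega|^2W+\omega^{q-1}|\nabla\omega||\nabla W|$ over $\{0<\omega<\delta\}$, which tends to $0$ with $\delta$.

\section{Monotonicity and Caccioppoli estimates}

Throughout this section $u$ is admissible. We write
$$M_q(x,t):=\big(P_t\omega^q(x)\big)^{1/q},\qquad m:=2p+2 .$$

\subsection{Estimates for powers of the gradient}

\begin{lem}\label{lem:mono}
Let $q\ge2p$. Then
\begin{equation}\label{mono}
\partial_t\big(t^{p/2}P_t\omega^q\big)\ge c^{-1}t^{p/2}P_t\big[\omega^{q-2}\big(q|D^2u|^2+q^2|\nabla\omega|^2\big)\big],
\end{equation}
with $c$ independent of $q$. In particular, $t\mapsto t^{1/4}M_q(x,t)$ is nondecreasing. Moreover, for every $u_0\in\R^N$,
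\begin{equation}\label{monow}
\partial_t\big(t^{p/2}P_t[\omega^{2p}|u-u_0|^2]\big)\ge-c\,t^{p/2}P_t\omega^{m}.
\end{equation}
\end{lem}

\begin{proof}
It suffices to argue at the origin. Let $\Sigma=tI$, $a:=Du\,y$ and $G:=(q-p)\nabla\omega$. Adding $(q-p)$ times \eqref{Bo} to $p$ times \eqref{EM} gives
\begin{equation}\label{combined}
\int\omega^q\Delta W=p\int\omega^qg:D^2W+2(p-1)\int\omega^{q-1}ZG\cdot Z\nabla W+(q-p)\int\omega^{q-2}H_qW .
\end{equation}
For $W=\gamma$ this reads
$$2\partial_t\E\omega^q=\E[\omega^{q-2}\mathcal Q]-\frac pt\E\omega^q,$$
where
\begin{align*}
\mathcal Q&:=p|a|^2-2(p-1)ZG\cdot a+(q-p)H_q\\
&=(q-p)\big(|D^2u|^2+\kappa|\nabla\omega|^2\big)+(p-1)|ZG-a|^2+|a|^2+\big(|G|^2-|ZG|^2\big).
\end{align*}
Every summand in the last line is nonnegative, because $\kappa>-1$ and $|ZG|\le|G|$. Since $|ZG|^2\le2|ZG-a|^2+2|a|^2$ and $q-p\ge q/2$, we have
\begin{equation}\label{Qlower}
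\mathcal Q\ge c^{-1}\big(q|D^2u|^2+q^2|\nabla\omega|^2+|a|^2\big).
\end{equation}
This proves \eqref{mono}. The monotonicity follows because $\frac p{2q}\le\frac14$.

Next let $q=2p$, $f:=|u-u_0|^2$ and $W=f\gamma$. An integration by parts shows that
$$\int\omega^qf\Delta\gamma=\int\omega^q\Delta W+\E\big[\omega^q\Delta f+2q\omega^{q-1}\nabla\omega\cdot\nabla f\big].$$
Hence \eqref{combined} gives
$$2\partial_t\E[\omega^qf]=\E[f\omega^{q-2}\mathcal Q]-\frac pt\E[\omega^qf]+\E\mathcal R,$$
with
\begin{align*}
\mathcal R:={}&\omega^q\big(\Delta f+p\,g:D^2f-2p\,Zy\cdot Z\nabla f\big)\\
&+\omega^{q-1}\big(2q\nabla\omega\cdot\nabla f+2(p-1)ZG\cdot Z\nabla f\big).
\end{align*}
We have $|\nabla f|\le2\omega\sqrt f$ and $|\Delta f|+|g:D^2f|\le c\omega^2+c\sqrt f|D^2u|$. Therefore, by Young's inequality and \eqref{Qlower},
$$|\mathcal R|\le c\omega^{q+2}+c\omega^q\sqrt f\big(|D^2u|+|a|\big)\le f\omega^{q-2}\mathcal Q+c\omega^{q+2}.$$
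This proves \eqref{monow}.
\end{proof}

For an arbitrary Lipschitz map, the following inequality holds only with a constant of order $\sqrt n$.

\begin{lem}[Mean value inequality]\label{lem:mean}
For all $x\in\R^n$ and $\tau>0$,
$$|u(x)-P_\tau u(x)|\le c\sqrt\tau\,M_m(x,\tau).$$
\end{lem}

\begin{proof}
Fix $n$ and $N$, and let $T$ be the best constant in this inequality over all admissible maps. By Lemma~\ref{lem:mono}, for $t\le\tau$ we have
$$|\partial_tP_tu(x)|\le\tfrac12\sqrt{n/t}\,M_m(x,t)\le\tfrac12\sqrt{n/t}\,(\tau/t)^{1/4}M_m(x,\tau).$$
Thus $T\le2\sqrt n<\infty$.

Write $M(t):=M_m(0,t)$ and $\bar u(t):=P_tu(0)$. By translation and scaling, it suffices to prove
\begin{equation}\label{meanclaim}
|u(0)-\bar u(1)|\le\tfrac12T+c\qquad\text{whenever }M(1)=1 .
\end{equation}
Choose $t_1\in(0,1)$ with $\sqrt{t_1}M(t_1)=\frac14$. Since $t^{1/4}M(t)$ is nondecreasing, we have $t_1\ge\delta:=2^{-8}$ and $\frac14\le M\le4$ on $[t_1,1]$. By the definition of $T$,
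$$|u(0)-\bar u(t_1)|\le T/4 .$$
If $t_1\le t_2\le\min\{1,t_1+\delta\}$, then Jensen's inequality gives
$$|\bar u(t_2)-\bar u(t_1)|\le P_{t_1}|u-P_{t_2-t_1}u|(0)\le T\sqrt\delta\,M(t_2)\le T/4 .$$
If $t_1+\delta\ge1$, we take $t_2=1$ and obtain \eqref{meanclaim}.

Otherwise, \eqref{mono} with $q=m$ provides $t_2\in[t_1,t_1+\delta]$ with $P_{t_2}|\nabla\omega^{m/2}|^2(0)\le c$. By Lemma~\ref{lem:gauss}(b), there is a set $E$ with $\gamma_{t_2}(E)\ge c^{-1}$ on which $\omega\ge c^{-1}$. By \eqref{monow}, H\"older's inequality and Lemma~\ref{lem:gauss}(a) with $r=m$,
$$P_{t_2}\big[\omega^{2p}|u-\bar u(1)|^2\big](0)\le cP_1\big[\omega^{2p}|u-\bar u(1)|^2\big](0)+c\le c .$$
Lemma~\ref{lem:gauss}(a) also gives $P_{t_2}|u-\bar u(t_2)|^2(0)\le c$. Integrating the triangle inequality over $E$, we find $|\bar u(t_2)-\bar u(1)|\le c$. This proves \eqref{meanclaim}.
\end{proof}

\subsection{Estimates for the excess}
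We now assume that $u$ satisfies
\begin{equation}\label{H}
M_m(x,\tau)\le7\qquad\text{whenever }\omega(x)\le\tfrac12\text{ and }0<\tau\le16 .
\end{equation}
The normalization in Section~\ref{sec:iteration} will guarantee this condition. Given $L$ with $|L|=1$ and $z\in\R^n$, we set $g_0:=L^TL$ and
$$W_t(x):=\int_0^\infty e^{-s}\gamma_{tI+sg_0}(x-z)\,ds .$$

\begin{lem}\label{lem:prop}
There is $K=K(p)\ge0$ such that, under \eqref{H}, for all $0<t\le t_0\le16$,
$$\int e_LW_t\,dx+\int_t^{t_0}\!\!\int\D\,W_{t'}\,dx\,dt'\le c\Big(\frac{t_0}t\Big)^K\int e_LW_{t_0}\,dx .$$
\end{lem}

\begin{proof}
We may assume $z=0$. It suffices to treat $t\in[t_0/2,t_0]$, since the general case follows by iteration. In Steps 1--3 we fix $s\ge0$ and take $\Sigma=tI+sg_0$, so that $\partial_t\gamma=\frac12\Delta\gamma$. We write
$$e:=e_L,\quad v:=u-Lx,\quad a:=Du\,y,\quad b:=Ly,\quad \beta:=\big(|b|^2+t^{-1}\big)^{1/2},$$
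and denote by $B$ the last expression in \eqref{equiv}. Note that $|Db|\le1/t$ and $t\beta^2\ge1$.

Let $\chi:=\chi_0(\omega)$, where $0\le\chi_0\le1$ is smooth, equals $1$ on $[0,\frac14]$ and vanishes on $[\frac12,\infty)$. Put $\rho:=1-\chi$ and
$$\Gamma:=\sigma\big(\rho|a-b|^2+\chi|a|^2\big).$$
By \eqref{equiv2} and \eqref{cutoff}, $\chi\le ce$ and $|\nabla\chi|\le c\sqrt{e\D}$. We shall use the identities
\begin{align}
\E[\sigma a\cdot f]&=\E[S:Df],\label{flux}\\
2\partial_t\E[f\cdot b]=2\partial_t\E[L:Df]&=\E\big[(Df\,y)\cdot b-(Df\,\Sigma^{-1}):L\big],\label{null}
\end{align}
valid for the $C^1$ maps $f:\R^n\to\R^N$ that occur below. The first is the weak form of \eqref{pL}. The second holds because $\int(L:Df)\Delta\gamma=\int Df:(L\,D^2\gamma)$.

\smallskip
\emph{Step 1: Evolution of the excess.} By \eqref{EM} with $q=p$,
\begin{equation}\label{EMp}
\frac2p\partial_t\E\omega^p=\E\big[\sigma|a|^2-(S\Sigma^{-1}):Du\big].
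\end{equation}
We subtract \eqref{null} with $f=u$. Using also \eqref{flux} with $f=b$ and $\E|b|^2=(L\Sigma^{-1}):L$, we get
$$2\partial_t\E B=\E\big[(\sigma a-b)\cdot(a-b)-((S-L)\Sigma^{-1}):Dv\big].$$
The last term in the bracket is bounded by $ce/t$, by \eqref{equiv}. By \eqref{equiv2} and Young's inequality,
\begin{align*}
(\sigma a-b)\cdot(a-b)&=\Gamma+\rho(\sigma-1)b\cdot(a-b)+\chi\big(|b|^2-\sigma a\cdot b-a\cdot b\big)\\
&\ge\tfrac12\Gamma-ce|b|^2-\chi\sigma a\cdot b-\chi a\cdot b .
\end{align*}
Moreover, \eqref{flux} with $f=\chi b$ gives $|\E[\chi\sigma a\cdot b]|\le c\,\E[e\beta^2+\beta\sqrt{e\D}]$. Hence
\begin{equation}\label{step1}
2\partial_t\E B\ge\tfrac12\E\Gamma-c\,\E\big[e\beta^2+\beta\sqrt{e\D}\big]-\E[\chi a\cdot b].
\end{equation}

\smallskip
\emph{Step 2: A Caccioppoli estimate.} By \eqref{Bo} with $q=p$ and \eqref{nondiv},
$$\frac2p\partial_t\E\omega^p=\E[\sigma H_p+\sigma a\cdot\Delta u],\qquad \sigma H_p\ge c^{-1}\D .$$
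Comparing with \eqref{EMp}, we find
$$c^{-1}\E\D\le\E\big[\sigma a\cdot(a-\Delta u)-(S\Sigma^{-1}):Du\big].$$
We now use \eqref{flux} with $f=\rho b$, together with the integration by parts formula
$$\E[\rho b\cdot(a-b-\Delta u)]=\E[Dv:D(\rho b)].$$
They turn the right-hand side into
\begin{align*}
\E\big[&\chi\sigma a\cdot(a-\Delta u)+\rho(\sigma a-b)\cdot(a-b-\Delta u)+b\cdot(S+Dv)\nabla\rho\\
&-\chi(S\Sigma^{-1}):Du-\rho((S-L)\Sigma^{-1}):Dv\big].
\end{align*}
By \eqref{equiv}, \eqref{equiv2} and $\sigma|\Delta u|^2\le c\D$, the integrand is at most
$$c\big(\sqrt\Gamma+\beta\sqrt e\big)\big(\sqrt\Gamma+\sqrt{\D}\big)+ce\beta^2 .$$
Therefore
\begin{equation}\label{step2}
\E\D\le c\,\E[\Gamma+e\beta^2].
\end{equation}

\smallskip
\emph{Step 3: The corrector.} It remains to handle the last term of \eqref{step1}, in which $a$ appears without the weight $\sigma$. For $\delta\in(0,1)$ to be chosen, set
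$$\tau:=\delta^2t_0,\qquad \tilde u:=\frac1\tau\int_0^\tau P_{\tau'}u\,d\tau',\qquad w:=u-\tilde u,\qquad f:=\chi w .$$
Then $\Delta\tilde u=\frac2\tau(P_\tau u-u)$. By \eqref{H} and Lemma~\ref{lem:mean}, on $\{\omega\le\frac12\}$ we have
\begin{equation}\label{wbounds}
|w|\le c\delta\sqrt t,\quad|\Delta\tilde u|\le\frac c{\delta\sqrt t},\quad|D\tilde u|+|Dw|\le c,\quad|\nabla(w\cdot b)|\le c\beta .
\end{equation}
We write
$$\chi a=\chi D\tilde u\,y+Df\,y-(\nabla\chi\cdot y)w .$$
Integrating by parts in the first term and applying \eqref{null} to the second, we obtain
\begin{align*}
\E[\chi a\cdot b]-2\partial_t\E[f\cdot b]={}&\E\big[\chi b\cdot\Delta\tilde u+D\tilde u:D(\chi b)+(Df\,\Sigma^{-1}):L\big]\\
&-\E[(w\cdot b)\nabla\chi\cdot y]\\
=:{}&I_1-I_2 .
\end{align*}
By \eqref{wbounds},
$$|I_1|\le c\,\E\big[\delta^{-1}e\beta^2+\beta\sqrt{e\D}\big].$$
For $I_2$ we write $\nabla\chi=A\nabla\chi-\kappa g\nabla\chi$ and integrate by parts in the first summand:
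$$I_2=\E\big[(w\cdot b)\dv(A\nabla\chi)+\nabla(w\cdot b)\cdot A\nabla\chi-\kappa(w\cdot b)Z\nabla\chi\cdot Zy\big].$$
On the support of $\nabla\chi$ we have $\frac14\le\omega\le\frac12$, and so $|Zy|\le4|a|\le c(\sqrt\Gamma+\beta\sqrt e)$. By \eqref{cutoff} and \eqref{wbounds},
$$|I_2|\le c\,\E\Big[\beta\sqrt{e\D}+\delta\sqrt t\,\beta\Big(\D+\sqrt{\D}\big(\sqrt\Gamma+\beta\sqrt e\big)\Big)\Big].$$
We insert these bounds into \eqref{step1}. Young's inequality and $t\beta^2\ge1$ then yield
\begin{equation}\label{step3}
2\partial_t\E[B+f\cdot b]\ge\big(\tfrac12-c\delta\big)\E\Gamma-c\delta\,\E[t\beta^2\D]-c\delta^{-1}\E[e\beta^2].
\end{equation}

\smallskip
\emph{Step 4: Integration in $s$.} We have
$$2\partial_s\gamma=g_0:D^2\gamma=\big(|b|^2-g_0:\Sigma^{-1}\big)\gamma,\qquad g_0:\Sigma^{-1}\le t^{-1}.$$
Since $\int_0^\infty e^{-s}\partial_s\gamma\,ds=W_t-\gamma_t\le W_t$ and $t\le16$, it follows that
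\begin{equation}\label{mixture}
\int_0^\infty e^{-s}\,t\beta^2\gamma\,ds\le(2t+2)W_t\le34\,W_t\quad\text{pointwise in }\R^n .
\end{equation}
Define
$$F(t):=\int_0^\infty e^{-s}\E[B+f\cdot b]\,ds .$$
By \eqref{wbounds}, $|f\cdot b|\le c\delta\,e\,t\beta^2$. Hence \eqref{equiv} and \eqref{mixture} give $F(t)\sim\int eW_t$ if $\delta=\delta(p)$ is small. Now integrate \eqref{step2} and \eqref{step3} against $e^{-s}ds$. The functions $e$ and $\D$ do not depend on $s$, so \eqref{mixture} applies to all terms containing $\beta^2$. After decreasing $\delta=\delta(p)$, we get
$$F'(t)\ge c^{-1}\int\D\,W_t\,dx-\frac ct\,F(t)\quad\text{on }[t_0/2,t_0].$$
Gr\"onwall's inequality completes the proof.
\end{proof}

Set $k:=K+p+2$. We say that $u$ is \emph{$\ep$-flat} if there are $L$ with $|L|=1$ and a probability measure $\nu$ on $[8,16]$ such that
\begin{equation}\label{flat}
\int P_te_L(z)\,d\nu(t)\le\ep(1+|z|^2)^k\qquad\text{for all }z\in\R^n .
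\end{equation}
We shall often use the following observation. If $\zeta$ is a standard Gaussian vector in $\R^N$, then $L^T\zeta$ has covariance $g_0$, and each of its moments is bounded independently of $n$ and $N$, because $|L|=1$.

\begin{lem}\label{lem:crude}
If $u$ satisfies \eqref{H} and \eqref{flat}, then for all $z\in\R^n$ and $0<t\le8$,
$$P_te_L(z)+\int_t^8P_{t'}\D(z)\,dt'\le c\,t^{-K-1}\ep(1+|z|^2)^k .$$
\end{lem}

\begin{proof}
For $s\le t$ we have
$$\gamma_t\le\det(I+sg_0/t)^{1/2}\gamma_{tI+sg_0}\le2\gamma_{tI+sg_0}.$$
Hence $\gamma_t(\cdot-z)\le ct^{-1}W_t$ for $t\le8$. On the other hand, $\int e_LW_{t_0}$ is the mean of $P_{t_0}e_L(z+\sqrt sL^T\zeta)$ with respect to $\zeta$ and $e^{-s}ds$. By \eqref{flat}, its $\nu$-average in $t_0$ is at most $c\ep(1+|z|^2)^k$. It remains to apply Lemma~\ref{lem:prop}.
\end{proof}

\section{Nondegenerate regime}

In this section we show that flatness improves under rescaling.

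\begin{lem}\label{lem:decay}
There are $\theta\in(0,\frac1{16})$ and $\ep_0\in(0,1)$, depending only on $p$, with the following property. Let $u$ be admissible, satisfy \eqref{H}, and be $\ep$-flat for some $\ep\in(0,\ep_0]$. Then there is $\lambda>0$ with $|\lambda-1|\le c\sqrt\ep$ such that the map
$$x\mapsto\frac{u(\sqrt\theta x)}{\lambda\sqrt\theta}$$
is $\frac\ep2$-flat.
\end{lem}

\begin{proof}
Let $L$ be as in \eqref{flat}, and put $e:=e_L$, $A_0:=I+\kappa g_0$ and $Q_\tau f:=\gamma_{\tau A_0}*f$. Note that $A_0\ge c^{-1}I$. For $z\in\R^n$ we write
$$\langle f\rangle:=\fint_{8\theta}^{16\theta}P_tf(z)\,dt,$$
which is an average with respect to a probability measure. Constants $c_\theta$ may depend on $p$ and $\theta$. In Steps 1--3 we assume $|z|\le1$.

If $p\ge2$, then $Q_\tau f$ is the mean of $P_\tau f(\cdot+\sqrt{\kappa\tau}L^T\zeta)$. If $p<2$, then $\det A_0\ge p-1$, and so $Q_\tau f\le cP_\tau f$ for $f\ge0$. In both cases Lemma~\ref{lem:crude} gives, for $0\le\tau\le2$ and $0\le\tau'\le1$,
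\begin{align}
\langle P_\tau Q_{\tau'}(e+\D)\rangle&\le c_\theta\ep,\label{small1}\\
P_tP_\tau Q_{\tau'}e(z)&\le c\ep\qquad\text{if }0\le t\le1\text{ and }\tau+\tau'\ge1 .\label{small2}
\end{align}
The constant in \eqref{small2} does not depend on $\theta$.

\smallskip
\emph{Step 1: Linearization.} Let $\psi_0$ be smooth, supported in $(\frac12,2)$, and equal to $1$ on $[\frac34,\frac54]$. Define the bounded smooth functions
$$\psi:=\psi_0(\omega),\qquad\phi:=\int_1^\omega\psi_0(r)\,dr,\qquad\xi:=\psi Du-L .$$
They satisfy $|\phi|^2+|\xi|^2\le ce$ and $|\nabla\phi|^2+|\nabla\psi|^2\le c\D$.

Suppose that $F$ is a matrix field with
\begin{equation}\label{Fcond}
|F|^2\le ce,\qquad|DF|^2+|\dv F|^2\le c\D .
\end{equation}
For the Gaussian with any center and with covariance $\tau I$ or $\tau A_0$, where $\tau\le2$, Lemma~\ref{lem:gauss}(d) gives
\begin{equation}\label{Fest}
\E\big[\sqrt{\D}\,|Fy|\big]\le c\tau^{-1/2}\E[e+\D].
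\end{equation}
We use this for two fields. The first is $F=\psi_1(\omega)(g_0-g)$, where $\psi_1\in C_c^\infty((0,\infty))$ equals $1$ on the support of $\psi_0$. The second is $F=\psi_2(\omega)Z$, where $\psi_2\in C_c^\infty((0,\infty)\setminus\{1\})$ equals $1$ on the support of $\psi_0'$. Both satisfy \eqref{Fcond}. Indeed, $|g-g_0|\le2|Z-L|$, while \eqref{nondiv} and \eqref{pointwise} give $|\dv g|+|\dv Z|\le c|D^2u|/\omega$.

For $\phi$ we have
$$A_0:D^2\phi=\dv(A\nabla\phi)+\kappa\dv\big((g_0-g)\nabla\phi\big).$$
Set $\phi_1:=\phi-Q_1\phi=-\frac12\int_0^1Q_\tau(A_0:D^2\phi)\,d\tau$. By \eqref{cutoff} and \eqref{Fest},
\begin{equation}\label{phi1}
|\phi_1|\le c\int_0^1\tau^{-1/2}Q_\tau(e+\D)\,d\tau .
\end{equation}

For $\xi$ we start from
$$\Delta\xi=D(\psi\Delta u)-\Delta u\otimes\nabla\psi+2\partial_j\psi\,\partial_jDu+(\Delta\psi)Du .$$
Here $\psi\Delta u=-\kappa Z\nabla\phi$ by \eqref{nondiv}, and $\Delta\psi=\dv(A\nabla\psi)-\kappa\dv(g\nabla\psi)$. By \eqref{cutoff}, we obtain
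$$\Delta\xi=-\kappa L\,D^2\phi+DR-\kappa\,\partial_j\big((g\nabla\psi)_jDu\big)+R_0,$$
where $R:=\kappa(L-Z)\nabla\phi$ and $|R_0|\le c\D$. Young's inequality gives
$$|R|^{3/2}\le c\min\{1,e\}^{3/4}\D^{3/4}\le c(e+\D).$$
We apply Lemma~\ref{lem:gauss}(c) to $DR$, and \eqref{Fest} with the second field $F$ to the term containing $g\nabla\psi$. For $\tau\le2$ this yields
\begin{equation}\label{xi1}
\big|P_\tau\Delta\xi+\kappa L\,D^2P_\tau\phi\big|\le c\tau^{-1/2}\Big(P_\tau(e+\D)+\big(P_\tau(e+\D)\big)^{2/3}\Big).
\end{equation}

\smallskip
\emph{Step 2: The comparison map.} Define
$$h:=\int_1^2\bigg(P_r\xi+\frac\kappa2\int_0^rL\,D^2P_\tau Q_1\phi\,d\tau\bigg)dr .$$
Since $\xi=P_r\xi-\frac12\int_0^rP_\tau\Delta\xi\,d\tau$ for every $r$, the estimates \eqref{xi1} and \eqref{small1} give
$$\langle|\xi-h|\rangle\le c_\theta\ep^{2/3}+c\int_0^2\langle|D^2P_\tau\phi_1|\rangle\,d\tau .$$
By \eqref{phi1} and \eqref{small1}, the averages $\langle P_\tau|\phi_1|\rangle$, $\langle P_\tau|\phi_1|^2\rangle$ and $\langle P_\tau|\nabla\phi_1|^2\rangle$ are at most $c_\theta\ep$. The same is then true of $\langle P_\tau|\phi_1|^{3/2}\rangle$. Applying Lemma~\ref{lem:gauss}(c) once to $\phi_1$ and once to $\nabla\phi_1$, we get
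$$\langle|D^2P_\tau\phi_1|\rangle\le c_\theta\min\big\{\tau^{-1}\ep^{2/3},\,\tau^{-1/2}\ep^{1/2}\big\}\le c_\theta\tau^{-3/4}\ep^{7/12}.$$
Therefore
\begin{equation}\label{approx}
\langle|\xi-h|\rangle\le c_\theta\ep^{7/12}.
\end{equation}

Next, observe that
$$\Delta h=2(P_2\xi-P_1\xi)+\kappa\int_1^2L\,D^2(P_rQ_1\phi-Q_1\phi)\,dr .$$
In $h$, $Dh$ and $\Delta h$, the functions $\xi$ and $\phi$ occur only through convolutions with Gaussians of covariance at least $c^{-1}I$, differentiated at most three times. Hence Lemma~\ref{lem:gauss}(c) and \eqref{small2} give
\begin{equation}\label{hbound}
P_t\big(|h|^2+|Dh|^2+|\Delta h|^2\big)(z)\le c\ep\qquad\text{for }0\le t\le1,\ |z|\le1 .
\end{equation}
In particular, $|h(0)|\le c\sqrt\ep$ and $|P_th(z)-h(0)|\le c(t+|z|)\sqrt\ep$. Together with Lemma~\ref{lem:gauss}(a), this shows that
\begin{equation}\label{hosc}
\langle|h-h(0)|^2\rangle\le c(\theta+|z|^2)\ep .
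\end{equation}

\smallskip
\emph{Step 3: From $L^1$ to $L^2$.} Let $\mathcal MP:=P+\frac\kappa2(L:P)L$ be the differential of $V$ at $L$. Then
$$|V(Du)-L-\mathcal M\xi|\le ce .$$
This follows from Taylor's formula where $|Du-L|\le\frac14$, and from \eqref{equiv2} elsewhere. Put $f:=V(Du)-L-\mathcal Mh$. By \eqref{small1}, \eqref{approx}, \eqref{hbound} and Lemma~\ref{lem:crude},
$$\langle|f|\rangle\le c_\theta\ep^{7/12},\qquad\langle|Df|^2\rangle\le c_\theta\ep,\qquad\sup_{8\theta\le t\le16\theta}P_t|f|(z)\le c_\theta\ep^{1/2}.$$
Lemma~\ref{lem:gauss}(b) therefore gives
$$\langle|f|^2\rangle\le\eta c_\theta\ep+c(\eta)c_\theta\ep^{13/12}.$$
Choosing first $\eta$ and then $\ep_0$ in terms of $p$ and $\theta$, we obtain $\langle|f|^2\rangle\le\theta\ep$.

Define $L'$ by $V(L')=L+\mathcal Mh(0)$. For small $\ep_0$ we have $|L'-L|\le c\sqrt\ep$. Since $V(Du)-V(L')=f+\mathcal M(h-h(0))$, the estimate \eqref{hosc} implies
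\begin{equation}\label{decayest}
\langle|V(Du)-V(L')|^2\rangle\le c\,\theta\ep\Big(1+\frac{|z|^2}\theta\Big)^k
\end{equation}
for $|z|\le1$.

\smallskip
\emph{Step 4: Conclusion.} If $|z|>1$, then $1+|z|^2\le2\theta(1+|z|^2/\theta)$. By Lemma~\ref{lem:crude},
$$\langle|V(Du)-V(L')|^2\rangle\le2\langle e\rangle+c\ep\le c\,\theta^{k-K-1}\ep\Big(1+\frac{|z|^2}\theta\Big)^k .$$
As $k\ge K+2$, the estimate \eqref{decayest} holds for all $z$, with $c$ independent of $\theta$. Fix $\theta=\theta(p)$ with $c\theta\le\frac14$, and set $\lambda:=|L'|$. We may assume that $\ep_0$ is so small that $\lambda^{-p}\le2$. Then \eqref{decayest} says that the rescaled map satisfies \eqref{flat} with $\ep/2$ and $L'/\lambda$ in place of $\ep$ and $L$, and with $\nu$ the uniform measure.
\end{proof}

\section{Degenerate regime}

We now show that a map which is not flat must have a growing gradient. We state this in the contrapositive form. Condition \eqref{H} is not needed here.

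\begin{lem}\label{lem:flat}
For every $\ep\in(0,1)$ there is $q=q(p,\ep)\ge4p$ with the following property. If $u$ is admissible and
\begin{equation}\label{slow}
P_1\omega^q(0)=1,\qquad P_t\omega^q(0)\le2\sqrt t\quad\text{for all }t\ge1,
\end{equation}
then the map $x\mapsto\sqrt8\,u(x/\sqrt8)$ is $\ep$-flat.
\end{lem}

\begin{proof}
Let $J$ be a large integer with $2^J\ge4p$. Set $q:=4^J$ and $q_j:=2^{-j}q$ for $0\le j\le J$. The constants below do not depend on $J$. For $2p\le r\le q$ put
$$d_r(t):=P_t\big[\omega^{r-2}\big(r|D^2u|^2+r^2|\nabla\omega|^2\big)\big](0).$$
By H\"older's inequality, $P_t\omega^r(0)\le2\sqrt t$ for $t\ge1$. Hence \eqref{mono} gives $\int_1^2d_r\,dt\le c$. We can therefore fix $t\in[1,2]$ at which
\begin{equation}\label{goodtime}
d_{2p}+d_q+d_{q_J}+\frac1J\sum_{j<J}d_{q_j}\le c .
\end{equation}
From now on $\gamma=\gamma_t$.

\smallskip
\emph{Step 1: The modulus of $Du$.} Let $\zeta:=-q\log\omega\in(-\infty,\infty]$. By Lemma~\ref{lem:mono}, $\E\omega^q\ge2^{-p/2}$, and by \eqref{goodtime}, $\E|\nabla\omega^{q/2}|^2\le c$. Thus Lemma~\ref{lem:gauss}(b) gives
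$$\gamma(\{\zeta\le c_1\})\ge c_1^{-1}$$
for some $c_1=c_1(p)$. Assume that $2^{J/2}\ge c_1$. For $J/2\le j<J$, let
$$f_j:=\min\{1,(2^{-j}\zeta-1)_+\},\qquad E_j:=\{2^j<\zeta<2^{j+1}\}.$$
The function $f_j$ vanishes on $\{\zeta\le c_1\}$ and equals $1$ on $\{\zeta\ge2^J\}$. Its gradient vanishes almost everywhere outside $E_j$. On $E_j$ we have $|\nabla f_j|=q_j|\nabla\omega|/\omega$ and $\omega^{q_j}\ge\exp(-2)$. Lemma~\ref{lem:gauss}(a) with $r=1$ therefore yields
$$c_1^{-1}\gamma(\{\zeta\ge2^J\})\le c_1^{-1}\E f_j\le\E|f_j-\E f_j|\le c\big(d_{q_j}\gamma(E_j)\big)^{1/2}.$$
The sets $E_j$ are disjoint. Summing over $j$ and using the Cauchy--Schwarz inequality and \eqref{goodtime}, we find $\gamma(\{\zeta\ge2^J\})\le cJ^{-1/2}$. Chebyshev's inequality gives $\gamma(\{\zeta\le-2^J\})\le c\exp(-2^J)$. Hence $E:=\{|\zeta|<2^J\}$ satisfies
$$\gamma(\R^n\setminus E)\le cJ^{-1/2}.$$
On $E$ we have $\omega^{q_J}\sim1$ and $|\omega-1|\le c2^{-J}$. By \eqref{goodtime}, it follows that $\int_E|D^2u|^2\gamma\,dx\le c2^{-J}$.

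\smallskip
\emph{Step 2: The direction of $Du$.} Let $F:=\omega^{p-1}Du$. Then $\E|DF|^2\le cd_{2p}\le c$. Integrating separately over $E$ and its complement, we get $\E|DF|\le cJ^{-1/4}$. By Lemma~\ref{lem:gauss}(a),
$$\int_E|Du-\E F|\,\gamma\,dx\le cJ^{-1/4}.$$
In particular, $\big||\E F|-1\big|\le cJ^{-1/4}$ for large $J$. Set $L:=\E F/|\E F|$. On $E$ we have $e_L^2\le c|Du-L|$. On the complement we use H\"older's inequality with $\E e_L^4\le c(1+\E\omega^{4p})\le c$. This gives $\E e_L^2\le cJ^{-1/4}$, and so, by Lemma~\ref{lem:gauss}(e),
\begin{equation}\label{near}
P_te_L(z)\le c\exp(|z|^2/2)\,J^{-1/8}.
\end{equation}

\smallskip
\emph{Step 3: Distant centers.} Let $t':=2+|z|^2$. By Lemma~\ref{lem:mono}, Lemma~\ref{lem:gauss}(e) and \eqref{slow},
$$P_t\omega^{2p}(z)\le(t')^{p/2}P_{t'}\omega^{2p}(z)\le c(t')^{p/2}\big(P_{t'}\omega^{4p}(0)\big)^{1/2}\le c(t')^p .$$
Hence $P_te_L(z)\le c(1+|z|^2)^p$ for all $z$. Since $k\ge p+1$, this is at most $\ep(1+|z|^2)^k$ when $|z|\ge R(p,\ep)$. For $|z|\le R(p,\ep)$, the same bound follows from \eqref{near} if $J=J(p,\ep)$ is large. After the rescaling in the statement, this implies \eqref{flat} with $\nu$ the Dirac mass at $8t$.
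\end{proof}

\section{Iteration}\label{sec:iteration}

We first combine the two regimes into a Liouville theorem.

\begin{prop}\label{prop:liouville}
There is $\alpha=\alpha(p)\in(0,1)$ such that, for all $n$ and $N$, every $p$-harmonic map $u:\R^n\to\R^N$ with $[Du]_{C^{0,\alpha}(\R^n)}<\infty$ is affine.
\end{prop}

\begin{proof}
Let $\theta$, $\ep_0$ and $c$ be the constants of Lemma~\ref{lem:decay}. Fix $\ep=\ep(p)\le\ep_0$ so small that
\begin{equation}\label{epschoice}
\prod_{i=0}^\infty\big(1-c\sqrt{2^{-i}\ep}\big)\ge\frac34,\qquad\prod_{i=0}^\infty\big(1+c\sqrt{2^{-i}\ep}\big)\le\frac43,
\end{equation}
with all factors positive. Let $q=q(p,\ep)$ be given by Lemma~\ref{lem:flat}, and set $\alpha:=1/q$. Note that $q\ge m$.

The map $u$ is admissible, and $M_q(x,t)\le\omega(x)+Ct^{\alpha/2}$ for some $C$ depending on $u$ and $n$. Hence
$$\mathcal N:=\sup_{x\in\R^n,\ t>0}\frac{M_q(x,t)-2\omega(x)}{t^{\alpha/2}}<\infty .$$
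If $\mathcal N\le0$, then $M_q(0,t)$ is bounded in $t$, and so $\fint_{B_R}\omega^p\,dx$ is bounded in $R$. Letting $R\to\infty$ in Lemma~\ref{lem:classical}, we see that $Du$ is constant.

Suppose now that $\mathcal N>0$. Choose $(x,t)$ at which the quotient is at least $2^{-1/q}\mathcal N$. After translating, dilating and multiplying $u$ by a constant, we may assume that $(x,t)=(0,1)$ and $M_q(0,1)=1$. For the new map and its constant $\mathcal N$ we then have
\begin{equation}\label{normal}
2\omega(0)+2^{-1/q}\mathcal N\le1,\qquad M_q(x,t)\le2\omega(x)+\mathcal Nt^{\alpha/2}\quad\text{for all }x,t .
\end{equation}
In particular, $M_q(0,t)\le2^{1/q}t^{\alpha/2}$ for $t\ge1$, so that \eqref{slow} holds. Moreover,
\begin{equation}\label{Hsource}
M_m(x,\tau)\le M_q(x,\tau)\le5\qquad\text{whenever }\omega(x)\le1\text{ and }\tau\le2 .
\end{equation}

Let $r_j:=(\theta^j/8)^{1/2}$. We construct numbers $\Lambda_j\in[\frac34,\frac43]$ such that
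$$u_j(x):=\frac{u(r_jx)}{r_j\Lambda_j}\quad\text{is }2^{-j}\ep\text{-flat}.$$
For $j=0$ this holds with $\Lambda_0=1$, by Lemma~\ref{lem:flat}. Suppose that $\Lambda_0,\dots,\Lambda_j$ have been constructed. By \eqref{Hsource}, the map $u_j$ satisfies \eqref{H}. Lemma~\ref{lem:decay} then gives $\lambda_j$ with $|\lambda_j-1|\le c\sqrt{2^{-j}\ep}$, and we set $\Lambda_{j+1}:=\lambda_j\Lambda_j$. By \eqref{epschoice}, $\Lambda_{j+1}\in[\frac34,\frac43]$. This completes the induction.

Taking $z=0$ in \eqref{flat} for $u_j$, we find $t_j\in[8,16]$ such that
$$\Big|\big(P_{t_j}|Du_j|^p(0)\big)^{1/2}-1\Big|\le\sqrt{2^{-j}\ep}.$$
On the other hand,
$$P_{t_j}|Du_j|^p(0)=\Lambda_j^{-p}P_{r_j^2t_j}\omega^p(0),$$
and $P_t\omega^p(0)\to\omega(0)^p$ as $t\to0$. Therefore $\omega(0)=\lim_j\Lambda_j\ge\frac34$. This contradicts \eqref{normal}.
\end{proof}

It remains to pass from the Liouville theorem to the interior estimate. We use the blow-up method of Simon \cite{Sim97}; compare \cite[Proposition 2.4]{LO26} for the scalar case. The regularization by an additional variable is as in \cite[Lemma 2.3]{Oh26}.

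\subsection*{Proof of Theorem~\ref{main}}
Let $\alpha$ be the exponent of Proposition~\ref{prop:liouville}.

\smallskip
\emph{Step 1: Smooth solutions.} We claim that, for all $n$ and $N$, every $p$-harmonic map $u$ that is smooth on $\overline{B_2}$ satisfies
\begin{equation}\label{apriori}
H(u):=\sup_{\substack{x,x'\in B_2\\x\ne x'}}\min\{d(x),d(x')\}^\alpha\,\frac{|Du(x)-Du(x')|}{|x-x'|^\alpha}\le C(n,N,p)\sup_{B_2}|Du|,
\end{equation}
where $d(x):=2-|x|$.

If this fails, there are such maps $u_j$ with $\sup_{B_2}|Du_j|\le1$ and with $H(u_j)$ finite and tending to infinity. Choose $x_j,x_j'$ at which the expression in \eqref{apriori} is at least $\frac12H(u_j)$, labelled so that $d_j:=d(x_j)\le d(x_j')$. Set
$$r_j:=|x_j-x_j'|,\qquad\mu_j:=|Du_j(x_j)-Du_j(x_j')|\le2 .$$
Then $d_j/r_j\to\infty$. The $p$-harmonic maps
$$v_j(x):=\frac{u_j(x_j+r_jx)-u_j(x_j)}{r_j\mu_j}$$
satisfy $[Dv_j]_{C^{0,\alpha}}\le4$ on $B_{d_j/(2r_j)}$. Moreover, $|Dv_j(\nu_j)-Dv_j(0)|=1$ for some unit vectors $\nu_j$. Let $L_j:=Dv_j(0)$. Along a subsequence, $v_j-L_jx$ converges in $C^1_{\mathrm{loc}}(\R^n)$ to a map $w$ which is not affine and satisfies $[Dw]_{C^{0,\alpha}(\R^n)}\le4$.

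If $L_j$ converges along a subsequence to some $L$, then $w+Lx$ is $p$-harmonic. This contradicts Proposition~\ref{prop:liouville}.

Otherwise $|L_j|\to\infty$, and we may assume that $L_j/|L_j|\to L$. In the weak form of the system for $v_j$, subtract the constant $|L_j|^{p-2}L_j$ and divide by $|L_j|^{p-2}$. In the limit we obtain
$$\dv\big(Dw+\kappa(L:Dw)L\big)=0\quad\text{in }\R^n .$$
This is a strongly elliptic system with constant coefficients, because $\kappa>-1$. Since $Dw$ grows at most like $|x|^\alpha$ with $\alpha<1$, the interior estimates for such systems show that $Dw$ is constant. This is again a contradiction, and \eqref{apriori} is proved.

\smallskip
\emph{Step 2: Approximation.} By scaling we may assume that $B_{4R}(x_0)=B_4$. For $\mu>0$, let $u_\mu$ be the minimizer of
$$v\mapsto\int_{B_4}(\mu^2+|Dv|^2)^{p/2}\,dx\qquad\text{in }u+W_0^{1,p}(B_4,\R^N).$$
The map $U_\mu(x,x_{n+1}):=(u_\mu(x),\mu x_{n+1})$ is $p$-harmonic from $B_4\times\R$ to $\R^{N+1}$, and $|DU_\mu|\ge\mu$. By Lemma~\ref{lem:classical}, it is smooth. We apply \eqref{apriori} and Lemma~\ref{lem:classical} to $U_\mu$ in dimensions $n+1$ and $N+1$, where the exponent $\alpha$ is the same. Using the minimality of $u_\mu$, we get
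$$\sup_{B_1}|Du_\mu|+[Du_\mu]_{C^{0,\alpha}(B_1)}\le C(n,N,p)\big(\mu+\|Du\|_{L^p(B_4)}\big).$$
As $\mu\to0$, the maps $u_\mu$ are bounded in $W^{1,p}(B_4,\R^N)$. By lower semicontinuity, every weak limit minimizes $\int_{B_4}|Dv|^p\,dx$ with the boundary values of $u$, and hence equals $u$. Passing to the limit in the last estimate, we obtain \eqref{mainest}. \qed

\end{document}
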